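# Infinitely many periodic orbits in the spatial restricted three-body problem, for every mass ratio

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the spatial circular restricted three-body problem at energies up to, and slightly above, the first critical value. For every mass ratio and every such energy, we prove that there are infinitely many collision-free periodic orbits around each primary. For every mass ratio and all but finitely many of these energies, infinitely many of the orbits are non-planar, and the energy level carries a set of KAM tori of positive measure. The main step shows that the retrograde orbit is linearly stable and has strictly positive vertical twist throughout this range.

## 1. Introduction

In a rotating frame centred at one primary, the Hamiltonian is
$$H=\tfrac12|p|^2-\frac{1-\mu}{|q|}+q_1p_2-q_2p_1-\mu\Big(\frac1{|q-(1,0,0)|}-1-q_1\Big),\qquad q,p\in\mathbb R^3 .$$
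We allow every $\mu\in(0,1)$, so both primaries are covered. The first critical value is
$$E_1(\mu)=-\min_{0<y<1}\Big(\frac{1-\mu}{y}+\frac{y^2}2+\frac{\mu y^2}{1-y}\Big).\tag{1}$$
For $E<E_1$ the level $\{H=E\}$ has a component lying over a bounded region around the origin. Poincaré proposed his last geometric theorem to find infinitely many periodic orbits on the planar part of this component. Moreno and van Koert [MvK2] generalized that theorem with the aim of finding non-planar ones.

### Previous results

- **Near integrable limits.** Infinitely many planar periodic orbits exist for small $\mu$ (Poincaré, Birkhoff [B]) and for very negative energy (Conley [C]). In these two regimes, non-planar orbits were found by Jefferys [J] and Howison–Meyer [HM]. For very negative energy, invariant tori were found by Kummer [K] and Meyer–Palacián–Yanguas [MPY].
- **The planar problem in general.** Birkhoff [B] found a retrograde orbit. The regularized component is of contact type [AFKP], so it has two or infinitely many periodic orbits [CHHL]. Liu and Salomão [LS1, LS2] proved Birkhoff's conjecture on disk-like sections for $\mu$ near $1/2$ and for Hill's problem. In those cases they also obtain infinitely many periodic orbits slightly *above* $E_1$. Joung and van Koert [JvK] note that even the nondegeneracy of the retrograde orbit was unknown in general, and they verify it by computer in a narrow energy range.
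- **The spatial problem in general.** Moreno and van Koert constructed global hypersurfaces of section [MvK1]. Their fixed-point theorem [MvK2], and its improvement by Limoge and Moreno [LM], would give arbitrarily long non-planar orbits under a twist condition. That condition has not been verified for the three-body problem.

### New results

Section 3 defines an explicit energy $E_*(\mu)>E_1(\mu)$.

**Theorem A.** *Let $0<\mu<1$ and $E\le E_*(\mu)$. The level $\{H=E\}$ contains a symmetric, nearly circular, planar retrograde orbit $\gamma_E$ around the origin, which depends analytically on $E$. It is nondegenerate and linearly stable in the spatial problem. Every neighbourhood of $\gamma_E$ in the level contains periodic orbits of arbitrarily large minimal period.*

**Theorem B.** *For every $\mu\in(0,1)$ there is a finite set $\mathcal F_\mu$ with the following property. If $E\le E_*(\mu)$ and $E\notin\mathcal F_\mu$, then every neighbourhood of $\gamma_E$ in $\{H=E\}$ contains:*

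1. *non-planar periodic orbits of arbitrarily large minimal period, symmetric about the $q_1q_3$-plane;*
2. *planar periodic orbits of arbitrarily large minimal period;*
3. *a set of invariant three-tori of positive measure.*

*For these energies the spatial flow is not ergodic, and $\gamma_E$ is orbitally stable within the planar level.*

For $E<E_1$, part 1 says that the return map of [MvK1] has interior periodic points of arbitrarily large period. This is the conclusion sought in [MvK2, LM], obtained here without a twist or convexity hypothesis.

One case remains open. At the finitely many energies in $\mathcal F_\mu$, I do not exclude that the orbits given by Theorem A are all planar.

The proof replaces the twist at the boundary of the global section by a twist at one orbit. Section 2 proves a variant of the Birkhoff–Lewis theorem [BL], using symmetric shooting as in [J, HM]. It needs only one Birkhoff coefficient to be nonzero. Sections 3–6 prove that this coefficient is positive, by explicit Fourier estimates in the spirit of Hill's lunar theory. Section 7 derives Theorem B by analytic continuation.

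## 2. A local twist theorem

For $(u,w)\in\mathbb C^2$ put $I=|u|^2/2$ and $J=|w|^2/2$. Let $\mathcal G(u,w,\lambda)$ be a smooth Hamiltonian near $0$, $2\pi$-periodic in the time $\lambda$, with equations $u'=2i\mathcal G_{\bar u}$ and $w'=2i\mathcal G_{\bar w}$. Assume
$$\mathcal G(u,-w,\lambda)=\mathcal G(\bar u,\bar w,-\lambda)=\mathcal G(u,w,\lambda),\tag{2}$$
$$\mathcal G=\alpha I+\beta J+\mathcal G_4+O(|(u,w)|^5),\qquad \mathcal G_4=\tfrac12(AI^2+2BIJ+CJ^2)+\tfrac D4\operatorname{Re}(u^2\bar w^2).\tag{3}$$
The coefficients are real, $0<\alpha<1$, and $D=0$ unless $\alpha=\beta$.

**Proposition 1.** *In each of the following cases, $0$ is a uniform limit of periodic solutions with real initial values whose minimal periods tend to infinity.*

- *(a) $A\ne0$. The solutions can be taken with $w\equiv0$.*
- *(b) $D=0$ and $AC\ne B^2$. The solutions can be taken with $w\neq0$.*
- *(c) $C\ne0$.*

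*Proof.* By (2), a solution with $u(0),w(0),u(\pi N)\in\mathbb R$ and $w(\pi N)\in i^k\mathbb R$ has period $4\pi N$. Put
$$(u,w)=(\pi N)^{-1/2}(e^{i\alpha\lambda}\hat u,\,e^{i\beta\lambda}\hat w),\qquad\lambda=\pi N\sigma .$$
The vector field in the time $\sigma$ is that of $\mathcal G_4$, up to an error $O(N^{-1/2})$ in $C^1_{\rm loc}(\mathbb C^2)$. The flow of $\mathcal G_4$ is complete, since it preserves $I+J$.

For any integer $m$ there are $N\to\infty$ with $(e^{i\pi N\alpha},e^{i\pi N\beta})\to(e^{i\pi m\alpha},e^{i\pi m\beta})$. It therefore suffices to find integers $m,k$ and an orbit of $\mathcal G_4$ that is a nondegenerate solution of
$$\hat u(0),\hat w(0)\in\mathbb R,\qquad e^{i\pi m\alpha}\hat u(1)\in\mathbb R,\qquad e^{i\pi m\beta}\hat w(1)\in i^k\mathbb R .\tag{4}$$

In (b) and (c) below, whenever $\hat w\neq0$, its argument advances by some $\Theta_0\neq0$. The periodic solutions then have mean angular speed $\beta+(\Theta_0+o(1))/\pi N$. These rational numbers tend to $\beta$ and differ from it, so the minimal periods tend to infinity. In (a) the same argument applies to $u$.

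(a) Work in the invariant plane $w=0$, with $m=0$ and $AI=\pm2\pi$.

(b) The map $(I,J)\mapsto(AI+BJ,BI+CJ)$ sends the open quadrant diffeomorphically onto an open cone. Choose a point of $2\pi(\mathbb Z\setminus0)^2$ in this cone, and take $m=k=0$.

(c) By (a) we may assume $A=0$. By (b) we may assume that $B=0$ if $D=0$.

Consider an orbit with $\hat u\equiv0$, $J>0$ and $\pi m\beta+CJ=k\pi/2$. It solves (4). Since $C\ne0$, it is nondegenerate exactly when $\operatorname{Im}(e^{i\pi m\alpha+iCJ}y(1))\ne0$, where
$$y'=iJ\big((B-C)y+D\bar y\big),\qquad y(0)=1 .$$
If $D=B=0$, take $m=1$. The quantity is then $\sin\pi\alpha\neq0$. If $D\ne0$ and $|D|\ge|B-C|$, take $m=0$ and $k=\pm1$. The quantity is then $\pm\cosh\big(J\sqrt{D^2-(B-C)^2}\big)\ne0$.

It remains to treat $0<|D|<|B-C|$. Let $\psi=\arg \hat u-\arg \hat w$ and $f=B-C+D\cos2\psi$. The function $f$ has no zeros. On $I+J=1$,
$$\mathcal G_4=\tfrac C2+fI-(f+\tfrac C2)I^2 .$$
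For small $h$ with the sign of $f$, the level $\mathcal G_4=C/2+h$ contains the curve
$$I=h/f+(f+C/2)h^2/f^3+O(h^3).$$
Let $\mathcal I(h)$ be the average of this function over $\psi$. One circuit of the curve takes time $\mathcal T(h)=2\pi|\mathcal I'(h)|$.

By homogeneity, $I\psi'+(\arg \hat w)'=2\mathcal G_4$. So during one circuit $\arg\hat w$ advances by
$$\Theta(h)=\pm2\pi\big((C+2h)\mathcal I'(h)-\mathcal I(h)\big).$$
Thus $\Theta(0)\ne0$, and
$$\Theta'(0)=\pm\int_0^{2\pi}\frac{(f+C)^2}{f^3}\,d\psi\ne0 .$$
Choose a small $h$ and $j\in\mathbb N$ with $j\Theta(h)\in2\pi\mathbb Z$. Start at a real point of this level, and rescale it so that $I+J=j\mathcal T(h)$. This solves (4) with $m=k=0$. The solution is nondegenerate because $\psi'\ne0$ and $\Theta'(h)\ne0$. ∎

## 3. Reduction

### The parameters

Define $n\ge1$ by
$$-2E(1-\mu)^{-2/3}=\mathcal E(n):=n^{-4/3}(n^2-2n+\mu).$$
The function $\mathcal E$ is increasing. Let $E_*(\mu)$ be the energy with $n=n_*$, where $n_*$ is given by this table.

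| $\mu$ | $(0,0.15]$ | $(0.15,0.3]$ | $(0.3,0.5]$ | $(0.5,1)$ |
|---|---|---|---|---|
| $n_*$ | $8$ | $10$ | $10.9$ | $11.5$ |

Put
$$\kappa=\frac1{n+1},\quad\omega=1-\kappa,\quad a=\Big(\frac{1-\mu}{n^2}\Big)^{1/3},\quad\varepsilon=\mu\kappa^2,\quad\varepsilon_l=\varepsilon a^{l-2}.$$

**Lemma 2.** *We have $E_*>E_1$. For $E\le E_*$ we have $a\le1/4$, and there is $t\in(0,1]$, continuous in $E$, such that with $\tau=t/1000$*
$$0.08t\le\kappa\le\tfrac19,\quad 1.68\,t\tau\le\varepsilon\le6.4\,t\tau,\quad\varepsilon_3\le0.6\,t\tau,\quad\varepsilon_l\le0.105\cdot4^{4-l}\,t\tau\ \ (l\ge4).\tag{5}$$

*Proof.* Let $\mathcal E_1=-2E_1(1-\mu)^{-2/3}$. We bound (1) in three ways.

- Dropping the factor $1/(1-y)$ gives $\mathcal E_1\ge3(1+2\mu)^{1/3}>\mathcal E(8)$.
- We have $y^2/(1-y)\ge27y^4/4$. The AM–GM inequality with weights $\frac34,\frac18,\frac18$ then gives $\mathcal E_1\ge4.858(1-\mu)^{1/12}\mu^{1/8}$. This exceeds $3.78>\mathcal E(10)$ on $[0.15,0.3]$, and $4.05>\mathcal E(10.9)$ on $[0.3,0.5]$.
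- For $\mu\ge\frac12$, the convex function in (1) has nonpositive derivative at $y=1-\mu$. So $\mu/(1-y)\ge1$ at its minimum, and $\mathcal E_1\ge3^{4/3}>\mathcal E(11.5)$.

Hence $E_*>E_1$.

The upper bounds on $\varepsilon,\varepsilon_3,\varepsilon_4$ hold with $t=\min(1,12.5\kappa)$. For $n\ge11.5$ this follows from $\mu(1-\mu)^{1/3}\le0.473$ and $\mu(1-\mu)^{2/3}\le0.326$. For $n<11.5$ it suffices, by monotonicity, to evaluate at $(\mu,n)=(0.15,8)$, $(0.3,10)$ and $(0.5,10.9)$.

Now decrease $t$ until one of these three bounds is an equality. The remaining inequalities follow from $a\le1/4$. ∎

### Longitude as time

Take $a$ as the unit of length and $\kappa$ as the unit of time. We use the classical polar-nodal variables:

- $r=|q|=e^x$ and $\Pi=q\cdot p$;
- $G=|q\times p|$ and $J=G-(q\times p)_3$;
- the longitude $\Omega$ of the node, and $\lambda=\Omega+{}$(argument of latitude).

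Then $p\cdot dq=\Pi\,dx+G\,d\lambda-J\,d\Omega$. With $w=\sqrt{2J}e^{i\Omega}$, these coordinates are analytic near planar retrograde motions, which form the set $w=0$. Moreover
$$q_1/r=\cos\lambda+Q/G,\qquad Q=\tfrac14\big(\operatorname{Re}(w^2e^{-i\lambda})-|w|^2\cos\lambda\big).$$
With the Legendre polynomials $P_l$, put
$$\Phi_0(x)=2\omega^2r-(\omega^2-2\kappa\omega)r^2+\kappa^2r^4,\qquad T(x,\sigma)=-\tfrac\varepsilon2r^2+\sum_{l\ge2}\varepsilon_lr^{l+2}P_l(\sigma).$$
The equation $H=E$ becomes
$$\Pi^2+(G+\kappa r^2)^2=\Phi_0(x)+2\kappa r^2J+2T(x,\cos\lambda+Q/G).\tag{6}$$

Solving (6) for $G$ gives the Hamiltonian of the flow on the level, with $\lambda$ as time. It is invariant under $w\mapsto-w$, and under $(x,\Pi,w,\lambda)\mapsto(x,-\Pi,\bar w,-\lambda)$. The composition of these two symmetries is the time-reversing reflection in the $q_1q_3$-plane.

Write $G=G_0+G_1+G_2+O(|w|^6)$, with $G_j$ of degree $2j$ in $w$. From now on $T$ and its derivatives are evaluated at $\sigma=\cos\lambda$. Put $\Phi=\Phi_0+2T$ and $S=\sqrt{\Phi-\Pi^2}$. Expanding (6) gives
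$$G_0=S-\kappa r^2,\qquad G_1=\kappa YJ+WQ,\qquad Y=\frac{r^2}S,\qquad W=\frac{T_\sigma}{SG_0},$$
$$2G_2=-\frac{G_1^2}S-\frac{2WQG_1}{G_0}+\frac{T_{\sigma\sigma}Q^2}{SG_0^2}.\tag{7}$$

For planar motion put $v=x'=\Pi/S$, $s=\sqrt{1+v^2}$ and $F=\sqrt\Phi$. Then $S=F/s$, and the Lagrangian is
$$L(x,v,\lambda)=Fs-\kappa r^2 .$$
Unless stated otherwise, we regard $S,G_0,Y,W$ as functions of $(x,v,\lambda)$.

## 4. Estimates near the circle

For a $2\pi$-periodic function $f$, let $\langle f\rangle$ be its mean, $\|f\|_2=\langle|f|^2\rangle^{1/2}$, and $\|f\|=\sum|\hat f(k)|$. Let $\|f\|_{\rm e}$ and $\|f\|_{\rm o}$ be the parts of this sum over even and odd $k$.

The symbol $[e,o]$ denotes any real function with
$$\|f\|_{\rm e}\le e\tau,\qquad\|f\|_{\rm o}\le o\tau,\qquad|\langle f\rangle|\le e\tau/2 .$$
Each Fourier coefficient of such a function is at most half the bound for its parity. This gives the product rule
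$$[e,o]\,[e',o']\subset \tau\,[ee'+oo',\ eo'+oe'],\tag{8}$$
and also $|\langle f\,(1\pm\cos2\lambda)\rangle|\le\frac34e\tau$.

Put $x^*=-\varepsilon b\cos2\lambda$, where $b=(3-\frac32\kappa)/(4-\omega^2)\in[0.88,1]$. Let $\mathcal X$ be the set of cosine series $x=x^*+y+z$ such that $y$ has only even harmonics, $z$ has only odd harmonics, and
$$\|y\|\le3.5\tau,\qquad|\langle y\rangle|\le2.7\tau,\qquad\|z\|\le13\tau,\qquad v=x'=[16,15].$$
In particular $x=[10,13]$. Define
$$T_0^*=\varepsilon(-\tfrac14+\tfrac34\cos2\lambda),\qquad T_1^*=3\varepsilon\cos2\lambda,\qquad T_2^*=\varepsilon(2+12\cos2\lambda).$$

**Lemma 3.** *Assume (5). Along every $x\in\mathcal X$,*
$$\begin{aligned}
L_x&=-\omega^2x+\tfrac12\varepsilon\kappa+(3-\tfrac32\kappa)\varepsilon\cos2\lambda+t[3.45,6.3],\\
L_v&=v+t[0.23,0.23],\\
V_0:=L_{xx}+\omega^2&=-3\omega^2(1-2\kappa)x+T_2^*-4\kappa T_1^*+(1-3\kappa)^2T_0^*+t[17.5,32],\\
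V_1:=L_{xv}&=[4.4,4.2],\qquad V_2:=L_{vv}-1=[10.2,5.1],\\
Y&=1+[31,32],\qquad\|Y_v\|\le0.033t,\\
Y_x&=2\omega+\omega(5-9\kappa)x-T_1^*-(2-6\kappa)T_0^*+t[9.4,13.3],\\
\omega W&=3\varepsilon\cos\lambda+t[5.8,2.9],\qquad\|W_v\|\le0.067\|W\|,\\
\omega W_x&=(12-6\kappa)\varepsilon\cos\lambda+t[31.3,17.5].
\end{aligned}$$

*Proof.* Every step uses (8) and $\kappa\le1/9$, with bounds rounded upward.

*The potential.* The Fourier coefficients of $P_l(\cos\lambda)$ and $P_l'(\cos\lambda)$ are nonnegative, with sums $1$ and $l(l+1)/2$. For $l\ge2$ the mean is at most half the sum. Also
$$e^{Nx}-1=1000\,\big[e^{0.01N}\cosh(0.013N)-1,\ e^{0.01N}\sinh(0.013N)\big].$$
Write $T_k=\partial_x^kT$. Summing over $l$ with (5) gives
$$T_0=T_0^*+t[0.51,1.12],\quad T_1=T_1^*+t[2.2,5],\quad T_2=T_2^*+t[10.4,23.7],$$
$$T_\sigma=3\varepsilon\cos\lambda+t[5.5,2.4],\qquad T_{\sigma x}=12\varepsilon\cos\lambda+t[27.4,13].$$

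*The Kepler part.* We have $\Phi_0(0)=1$. The first four derivatives of $\Phi_0/2$ at $0$ are
$$2\kappa,\qquad-1+6\kappa+3\kappa^2,\qquad-3+14\kappa+21\kappa^2,\qquad-7+30\kappa+105\kappa^2 .$$
For $j\ge5$ the $j$-th derivative is at most $4^{j-3}$ in absolute value. So $\Phi_0/2$ and its first two derivatives differ from their linear Taylor polynomials by $t[0.14,0.14]$, $t[0.42,0.4]$ and $t[0.96,0.93]$.

*The square root.* Write $F_k=\partial_x^kF$ and $f_2=4\kappa-\omega^2$. Let $\Delta$ denote the deviation from the value at $x=0$, $T=0$. Differentiating $F^2=\Phi$ gives
$$\begin{aligned}\Delta F&=\tfrac12\Delta\Phi-\tfrac12(\Delta F)^2,\\ \Delta F_1&=\tfrac12\Delta\Phi_x-2\kappa\Delta F-\Delta F\,\Delta F_1,\\ \Delta F_2&=\tfrac12\Delta\Phi_{xx}-4\kappa\Delta F_1-f_2\Delta F-\Delta F\,\Delta F_2-(\Delta F_1)^2 .\end{aligned}$$
Solve these successively by iteration. The iteration preserves the following bounds.

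| | linear part | remainder | total |
|---|---|---|---|
| $\Delta F$ | $2\kappa x+T_0$ | $t[0.2,0.2]$ | $[9.4,4.3]$ |
| $\Delta F_1$ | $f_2x+T_1-2\kappa T_0$ | $t[0.9,0.8]$ | $[33.9,19.1]$ |
| $\Delta F_2$ | $(8\kappa-3\omega^2(1-2\kappa))x+T_2-4\kappa T_1+(1-3\kappa)^2T_0$ | $t[5,4.2]$ | $[151.5,70.3]$ |

*Products and quotients.* We have $s=1+t[0.25,0.25]$ and $r^2=1+2x+t[0.55,0.53]$. Consequently
$$S=1+[9.7,4.6],\qquad G_0/\omega=1+[8.5,2],\qquad\omega/(SG_0)=1+[18.7,7],\tag{9}$$
$$Y=1+2\omega x-T_0+t[1.45,1.45],\qquad\partial_x\log(SG_0)=2\kappa+[76,43],$$
$$F_1/F=2\kappa-\omega(1-5\kappa)x+T_1-4\kappa T_0+t[1.4,1.25]=2\kappa+[36.6,20.6].$$
The lemma follows by substituting these bounds into
$$L_x=F_1s-2\kappa r^2,\quad L_v=Sv,\quad L_{xx}=F_2s-4\kappa r^2,\quad L_{xv}=F_1v/s,\quad L_{vv}=F/s^3,$$
$$Y_x=Y\Big(2-\frac{F_1}F\Big),\quad Y_v=\frac{Yv}{s^2},\quad W_x=\frac{T_{\sigma x}-T_\sigma\,\partial_x\log(SG_0)}{SG_0},\quad W_v=\frac{Wv}{s^2}\Big(1+\frac S{G_0}\Big).$$
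For example, the remainder in $V_0$ is $t$ times
$$[10.4,23.7]+\tfrac49[2.2,5]+[0.51,1.12]+[5,4.2]+1.23[0.25,0.25]+\tfrac49[0.55,0.53].\qquad∎$$

Substituting $x=x^*+y+z$ gives
$$V_0=\varepsilon(m_0+m_2\cos2\lambda)-3\omega^2(1-2\kappa)(y+z)+t[17.5,32],\tag{10}$$
where $1.75\le m_0\le1.89$ and $12.6\le m_2\le15.75$.

By (5), $1-\omega^2\ge153.6\tau$ and $t\tau/\omega\le0.0136\kappa t$. The second inequality gives
$$\|W\|\le0.38\kappa t,\quad\|W\|_2\le0.22\kappa t,\quad\|W_v\|\le0.026\kappa t,$$
$$\|W_x\|_{\rm e}\le0.426\kappa t,\quad\|W_x\|_{\rm o}\le1.283\kappa t,\quad\|W_x\|_2\le0.956\kappa t.\tag{11}$$

### The second variation

For $0\le\theta\le2.1\kappa$, let $\mathcal H_\theta$ be the $H^1$-closure of the span of the functions $e_k=e^{i(k+\theta)\lambda}$. On it consider the Hermitian form
$$\mathfrak q(\xi)=\big\langle(1+V_2)|\xi'|^2+V_1(|\xi|^2)'+(V_0-\omega^2)|\xi|^2\big\rangle .$$
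Call $\eta\in\mathcal H_\theta$ *high* if it involves only modes with $|k|\ge2$.

**Lemma 4.** *Let $x\in\mathcal X$.*

1. *If $\eta$ is high and $\zeta\in\operatorname{span}(e_{1},e_{-1})$ has $\|\zeta\|_2=1$, then $\mathfrak q(\eta)\ge0.65\|\eta'\|_2^2$ and $|\mathfrak q(\zeta,\eta)|\le0.11t\|\eta'\|_2$.*
2. *For $\theta=0$ we have $\mathfrak q(\sqrt2\cos\lambda)\ge0.132t$. The form is negative on constants and positive definite on functions of mean zero.*
3. *For $1.8\kappa\le\theta\le2.1\kappa$ we have $\mathfrak q(e_1)\ge0.404t$. The form is negative definite on $\operatorname{span}(e_0,e_{-1})$ and positive definite on the span of the other modes.*

*Proof.* 1. High modes have $|k+\theta|\ge1.76$ and $1-\omega^2/(k+\theta)^2\ge0.746$. The norms of $V_0,V_1,V_2$ are at most $0.212t$, $0.0086t$ and $0.0153t$. This gives the first bound.

The first term of (10) couples $\zeta$ to $\eta$ only through $e_{\pm3}$, with coefficient at most $0.0504t$. The other terms of (10) have norm at most $0.099t$. The second bound follows from
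$$\frac{0.0504}{2.76}+\frac{0.099}{1.76}+0.0086\Big(1+\frac{1.24}{1.76}\Big)+0.0153\cdot1.24<0.11 .$$
So minimizing over high modes lowers $\mathfrak q(\zeta)$ by at most $(0.11t)^2/0.65\le0.019t$.

2. The lower bound on $\varepsilon$ gives $\varepsilon(m_0+m_2/2)\ge\frac34\cdot17.5\,t\tau$. Also $|\hat y(0)|+|\hat y(2)|\le3.1\tau$. Therefore
$$\mathfrak q(\sqrt2\cos\lambda)\ge(153.6-9.3-4.4-7.65)\tau\ge0.132t .$$
For $\sqrt2\sin\lambda$ we lose at most a further $(39.2+13.2)\tau$, which leaves $0.079t$. Sine series and cosine series are $\mathfrak q$-orthogonal, so part 1 gives positivity. Clearly $\mathfrak q(1)<0$.

3. For $|k|\le1$, $\mathfrak q(e_k)$ differs from $(k+\theta)^2-\omega^2$ by at most $|\langle V_0\rangle|+1.54|\langle V_2\rangle|\le0.037t$. Hence
$$\mathfrak q(e_1)\ge0.404t,\qquad\mathfrak q(e_0)\le-0.69,\qquad\mathfrak q(e_{-1})\le-0.067t .$$
Finally $|\mathfrak q(e_0,e_{-1})|\le0.04t$. Together with part 1, this gives both definiteness claims. ∎

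In parts 2 and 3 the form is therefore nondegenerate, of index $1$ and $2$ respectively.

## 5. The retrograde orbit

**Proposition 5.** *The Euler–Lagrange equation of $L$ has exactly one solution in $\mathcal X$. It depends analytically on $E$.*

*Proof.* We first show that a solution in $\mathcal X$ satisfies the defining inequalities strictly. By Lemma 3 and the choice of $b$,
$$(y+z)''+\omega^2(y+z)=\tfrac12\varepsilon\kappa+t[3.45,6.3]-\big(t[0.23,0.23]\big)'.$$
Write $z=z_1\cos\lambda+z^\perp$, where $z^\perp$ has no first harmonic. Dividing the $k$-th Fourier coefficient by $\omega^2-k^2$ gives
$$|\langle y\rangle|\le2.64\tau,\quad\|y\|\le3.37\tau,\quad\|v\|_{\rm e}\le15.5\tau,\quad\|z^\perp\|\le0.88\tau,\quad\|(z^\perp)'\|\le2.63\tau .$$

To bound $z_1$, put $\mathcal R(x)=2\langle L_x\cos\lambda-L_v\sin\lambda\rangle$, which vanishes at a solution. We estimate $\mathcal R$ at $x-z=[10,0]$.

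For odd $l\ge3$ the coefficient of $\cos\lambda$ in $P_l(\cos\lambda)$ is at most $3/8$. So $T_1-2\kappa T_0$ contributes at most
$$\sum_{l\ \rm odd}\varepsilon_l(l+2)\big(\tfrac38+e^{0.01(l+2)}-1\big)\le1.37\,t\tau .$$
Along $x-z$, the identities in the proof of Lemma 3 give $\|\Delta F\|_{\rm o}\le0.67t\tau$ and $\|\Delta F_1\|_{\rm o}\le3.6t\tau$. The remaining terms of $L_x$ and $L_v$ thus contribute at most $0.06t\tau$ and $0.011t\tau$. Hence $|\mathcal R(x-z)|\le1.45t\tau$.

The segment from $x-z$ to $x$ lies in $\mathcal X$. Along it, the derivative of $\mathcal R$ is
$$z_1\mathfrak q(\sqrt2\cos\lambda)+\mathfrak q(z^\perp,2\cos\lambda).$$
The last term involves only even harmonics of the $V_j$, and is at most
$$(64.5\cdot0.88+2.2\cdot3.51+5.1\cdot2.63)\tau^2\le0.08t\tau.$$
By Lemma 4, $|z_1|\le1.53\tau/0.132\le11.6\tau$. So $\|z\|<13\tau$ and $\|v\|_{\rm o}<15\tau$.

Now replace each $\varepsilon_l$ by $h\varepsilon_l$ and $t$ by $\sqrt h\,t$, for $0<h\le1$. This preserves (5). The solutions in $\mathcal X$ are nondegenerate and interior, and they form a compact set because they solve a regular ODE. So their number does not depend on $h$.

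At $h=0$ the circle $x=0$ is a nondegenerate solution. Its unique continuation has size $O(h)$, while $\mathcal X$ has size of order $\sqrt h$. So the number of solutions is one. Analyticity follows from the implicit function theorem. ∎

This solution is $\gamma_E$. The family is connected and shrinks to the primary as $E\to-\infty$. For $E<E_1$ it therefore lies in the component around that primary.

### Vertical oscillations

Along $\gamma_E$ the linearized vertical equation is
$$w'=i(\nu w+g\bar w),\qquad\nu=\kappa Y-\tfrac12W\cos\lambda,\qquad g=\tfrac12We^{i\lambda}.$$
Put $\nu_0=\langle\nu\rangle$. Lemma 3 gives $0.908\kappa\le\nu_0\le1.026\kappa$ and the following bounds.

| | even harmonics | odd harmonics | each coefficient |
|---|---|---|---|
| $g$ | $0.0125t$ | $0.0033t$ | $0.076\kappa t$ |
| $\nu-\nu_0$ | $0.016t$ | $0.007t$ | $0.092\kappa t$ |

We seek a periodic solution of $\rho'=i(2\nu\rho+g+\bar g\rho^2)$. This is a fixed point of the compact map
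$$\rho\mapsto i(\partial_\lambda-2i\nu_0)^{-1}\big(g+2(\nu-\nu_0)\rho+\bar g\rho^2\big).$$
The divisors are at least $1.816\kappa$ for the mean, $1.77$ for the other even modes, and $0.77$ for odd modes. So the map preserves the set
$$|\langle\rho\rangle|\le0.045t,\qquad\|\rho-\langle\rho\rangle\|_{\rm e}\le0.009t,\qquad\|\rho\|_{\rm o}\le0.006t .$$
Schauder's theorem gives a fixed point.

Write $\nu+\operatorname{Re}(g\bar\rho)=\beta+\chi'$, with $\beta$ constant and $\chi$ periodic of mean zero. Then $0.9\kappa\le\beta\le1.05\kappa$ and $\|\chi\|\le0.016t$. By substitution, the vertical solutions of action one are
$$w=\sqrt{2/d}\,\big(e^{i(\vartheta+\chi)}+\rho e^{-i(\vartheta+\chi)}\big),\qquad d=1-|\rho|^2,\qquad\vartheta'=\beta .\tag{12}$$

On these solutions $J=J_0+\operatorname{Re}(J_2e^{2i\vartheta})$ and $Q=Q_0+\operatorname{Re}(Q_2e^{2i\vartheta})$, where
$$J_0=\frac{1+|\rho|^2}d,\qquad Q_0=\frac{\operatorname{Re}(\rho e^{-i\lambda})}d-\frac{J_0}2\cos\lambda,$$
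$$J_2=\frac{2\bar\rho e^{2i\chi}}d,\qquad Q_2=\frac{e^{2i\chi}}{2d}\big(e^{-i\lambda}-2\bar\rho\cos\lambda+\bar\rho^2e^{i\lambda}\big).$$
Since $\|e^{2i\chi}/d-1\|\le0.037t$, we obtain
$$\begin{gathered}J_0\ge1,\quad\|J_0-1\|\le0.0073t,\quad\|Q_0+\tfrac12\cos\lambda\|_{\rm o}\le0.058t,\quad\|Q_0\|_{\rm e}\le0.007t,\\ \|J_2\|\le0.125t,\quad\|J_2\|_{\rm o}\le0.017t,\quad\|Q_2-\tfrac12e^{-i\lambda}\|\le0.083t,\quad\|Q_2\|_{\rm e}\le0.028t.\end{gathered}\tag{13}$$

### Stability and normal form

The index of $\mathfrak q$ changes between $\theta=0$ and $\theta=2\beta$. So $\mathfrak q$ has a kernel at some $\theta=\alpha$ with
$$0<\alpha<2\beta<\tfrac14 .\tag{14}$$
The planar and vertical linearized equations decouple. Their multipliers are $e^{\pm2\pi i\alpha}$ and $e^{\pm2\pi i\beta}$. Thus $\gamma_E$ is nondegenerate and linearly stable.

In the orientation used in (3), the planar exponent is $+\alpha$ rather than $-\alpha$. Indeed, at $h=0$ in the homotopy above it equals $-\omega\equiv\kappa\pmod 1$, and (14) holds for all $h>0$.

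Apply Floquet's theorem, and then Birkhoff normalization in degrees three and four. Both steps can be done preserving the two symmetries. For the first step, this is because the multipliers are simple within each block. For the second, the generating functions without resonant terms are unique.

Only monomials of even degree in $w$ occur. By (14), none of the cubic ones is resonant. The resonant quartic ones are $I^2$, $IJ$, $J^2$ and, when $\alpha=\beta$, the monomial $u^2\bar w^2$ and its conjugate. So the Hamiltonian takes the form (2)–(3).

The numbers $\alpha,\beta,A,B,C$ are analytic in $E$ on $(-\infty,E_*]$, including at energies where $\alpha=\beta$. The reason is that $A,B,C$ are averages of the quartic terms left after the cubic terms are removed, and the divisors used up to that point never vanish.

## 6. The vertical twist is positive

**Proposition 6.** *For every $\mu\in(0,1)$ and $E\le E_*(\mu)$ we have $C\ge0.4\kappa^2$.*

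*Proof.* Evaluate $w$ on (12), and let averages run over both $\lambda$ and $\vartheta$.

**Step 1: a variational formula.** Let $Z=(\xi,\delta\Pi)$ be the deviation of $(x,\Pi)$ from $\gamma_E$. The only cubic terms that affect $C$ are $\ell(Z)=d_{(x,\Pi)}G_1\cdot Z$.

Removing them shifts $Z$ by the forced response $Z_*$ of the linearized planar equation. The quartic term at $Z=0$ then becomes $G_2+\frac12\ell(Z_*)$. Hence $C=2\langle G_2\rangle+\langle\ell(Z_*)\rangle$.

The last term is the critical value of
$$\big\langle2\,\delta\Pi\,\xi'+d^2_{(x,\Pi)}G_0(Z,Z)+2\ell(Z)\big\rangle .$$
Since $\partial_\Pi^2G_0<0$, we can eliminate $\delta\Pi$ by completing the square. In the variables $(x,v)$ this leaves
$$\mathfrak q(\xi)+2\langle\xi\,\partial_xG_1+\xi'\,\partial_vG_1\rangle,$$
plus the nonnegative term $\langle(\partial_\Pi G_1)^2/|\partial_\Pi^2G_0|\rangle$.

Put $M_j=\kappa J_jY+Q_jW$ for $j=0,2$. Separating the harmonics in $\vartheta$ gives
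$$C\ge2\langle G_2\rangle+c_0+\tfrac12c_2 .\tag{15}$$
Here $c_j$ is the critical value on $\mathcal H_{j\beta}$ of
$$\mathfrak q(\xi)+2\operatorname{Re}\big\langle e^{ij\beta\lambda}(M_{j,x}\bar\xi+M_{j,v}\bar\xi')\big\rangle .$$
For $j=0$, reversibility lets us restrict to real cosine series.

By Lemma 4, each $c_j$ is a maximum over the negative subspace of a minimum over the positive subspace. We get a lower bound by fixing any vector in the negative subspace and minimizing.

The positive subspace is spanned by the high modes and one unit vector $\zeta$, namely $\sqrt2\cos\lambda$ or $e_1$. Suppose that the linear term on this subspace is $2\operatorname{Re}\mathfrak f$, where $|\mathfrak f(\zeta)|\le f_1\kappa t$ and $|\mathfrak f(\eta)|\le f_\perp\kappa t\|\eta'\|_2$ for high $\eta$. By Lemma 4 and completion of squares, minimizing lowers the value by at most
$$\kappa^2\Big(\frac{f_\perp^2}{0.65}+\frac{(f_1+0.17f_\perp)^2}{\mathfrak q(\zeta)/t-0.019}\Big).\tag{16}$$

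**Step 2: the term $c_0$.** Fix the constant $\varphi=3\kappa/(2\omega)\le1.6875\kappa$. Lemma 3 and (10), (11), (13) give
$$\langle V_0\rangle\ge-0.0169,\qquad\langle J_0Y_x\rangle\ge2\omega-0.0182,\qquad\langle Q_0W_x\rangle\ge-3.35\varepsilon/\omega-0.068\kappa .$$
Therefore
$$\mathfrak q(\varphi)+2\varphi\langle M_{0,x}\rangle\ge3.41\kappa^2-10.05\,\varepsilon\kappa/\omega^2 .$$

The linear term on the positive subspace is $\mathfrak f(\xi)=\langle R_0\xi+R_1\xi'\rangle$, where
$$R_0=(\kappa Y_x+\varphi V_0)+\kappa(J_0-1)Y_x+Q_0W_x,\qquad R_1=M_{0,v}+\varphi V_1 .$$
In $\kappa Y_x+\varphi V_0$ the terms linear in $x$ nearly cancel, leaving $\frac12\kappa\omega x$. The explicit multiples of $\varepsilon\cos2\lambda$ in $R_0$ have total coefficient $-(3-\frac32\kappa)/\omega$ plus a number in $[0,20\kappa]$. This is at most $3/\omega$ in absolute value. Also $\|Y_x\|\le2.17$.

We add the contributions of $x$, the remainders in $Y_x$ and $V_0$, the factor $J_0-1$, the term $Q_0W_x$, and the explicit terms, in that order:
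$$\begin{aligned}\|R_0\|_{\rm o}&\le(6.5+13.3+54+16+247)\kappa\tau\le0.337\kappa t,\\ \|R_0-\langle R_0\rangle\|_{\rm e}&\le(1.75+9.4+29.6+16+197+262)\kappa\tau\le0.516\kappa t .\end{aligned}$$
Moreover $\|R_1\|\le0.063\kappa t$. So we may take
$$f_1=0.283\ge\frac{0.337+0.063}{\sqrt2},\qquad f_\perp=0.263\ge\frac12\sqrt{\frac{0.337^2+0.516^2}2}+\frac{0.063}{\sqrt2}.$$
Then (16) is at most $1.06\kappa^2$, and
$$c_0\ge2.35\kappa^2-10.05\,\varepsilon\kappa/\omega^2 .\tag{17}$$

**Step 3: the term $c_2$.** Fix the zero vector in the negative subspace. By (11) and (13),
$$\|M_{2,x}\|_2\le(0.125\cdot2.17+0.583\cdot0.956)\kappa t\le0.83\kappa t,\qquad\|M_{2,v}\|\le0.02\kappa t .$$
We have $\|Y_x\|_{\rm e}\le2.1$ and $\|Y_x\|_{\rm o}\le0.08$. So the coefficient of $e^{i\lambda}$ in $M_{2,x}$ is at most
$$(0.017\cdot2.1+0.125\cdot0.08+0.583\cdot0.213+0.028\cdot0.642)\kappa t\le0.19\kappa t .$$
Taking $f_1=0.215$ and $f_\perp=0.5$ in (16) gives
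$$c_2\ge-0.62\kappa^2 .\tag{18}$$

**Step 4: the term $\langle G_2\rangle$.** Lemma 3, (11) and (13) give
$$\langle WQ\rangle\le0.02\kappa-\frac{3\varepsilon}{4\omega},\qquad\|WQ\|_2\le0.16\kappa,\qquad\langle YJ\rangle\le1.024,\qquad\|YJ-1\|_2\le0.13 .$$
Thus $\|G_1-\kappa\|_2\le0.29\kappa$, and by (9), $\|\omega G_1/G_0-\kappa\|_2\le0.305\kappa$. Expanding about $\kappa$ and using the Cauchy–Schwarz inequality,
$$\Big\langle\frac{G_1^2}S\Big\rangle\le1.191\kappa^2-\frac{3\varepsilon\kappa}{2\omega},\qquad\Big\langle\frac{2WQG_1}{G_0}\Big\rangle\le0.155\kappa^2-\frac{3\varepsilon\kappa}{2\omega}.$$

For the last term of (7), use
$$T_{\sigma\sigma}=3\varepsilon r^4\,|1-are^{i\lambda}|^{-5}.$$
At $x=0$ this function has nonnegative Fourier coefficients and mean at least $3\varepsilon$. For $|x|\le0.023$ its logarithmic $x$-derivative is at most $5.72$ in absolute value. So along $\gamma_E$ it is at least $0.876$ times its value at $x=0$.

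By (9), $1/(SG_0^2)\ge0.965/\omega^2$. By (13), the $\vartheta$-average of $Q^2$ satisfies
$$Q_0^2+\tfrac12|Q_2|^2\ge\tfrac14\cos^2\lambda-0.065|\cos\lambda|+\tfrac12(0.417)^2\ge0.2175\cos^2\lambda+0.054 .$$
The last term of (7) therefore has mean at least $0.41\varepsilon/\omega^2$. Hence
$$2\langle G_2\rangle\ge-1.35\kappa^2+\frac{3\varepsilon\kappa}\omega+\frac{0.41\varepsilon}{\omega^2}.\tag{19}$$

**Step 5: conclusion.** Insert (17), (18) and (19) into (15):
$$C\ge0.69\kappa^2-\frac\varepsilon{\omega^2}(7.39\kappa-0.41).$$
We have $7.39\kappa-0.41\le33.4\kappa^2$ and $\varepsilon/\omega^2\le0.0081$. Therefore $C\ge0.4\kappa^2$. ∎

**Proof of Theorem A.** Section 5 gives $\gamma_E$, its stability and its normal form. Proposition 6 and Proposition 1(c) give the periodic orbits. ∎

## 7. Proof of Theorem B

Fix $\mu$. We first compute the invariants as $E\to-\infty$, that is, as $\kappa\to0$. This is the classical lunar limit; compare [K, MPY].

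**Lemma 7.** *Up to errors $O(\kappa^{8/3})$,*
$$\alpha=\kappa+\tfrac34\mu\kappa^2,\qquad\beta=\kappa-\tfrac34\mu\kappa^2,\qquad(A,B,C)=\kappa^2\big(3-\tfrac34\mu,\ 3-3\mu,\ 3+\tfrac34\mu\big).$$

*Proof.* These numbers are invariants of the return map, so we may use another section. Take Poincaré's variables: the Kepler action $\Lambda$, the mean longitude $\ell$, the variable $w$, and $u=\sqrt{2I}e^{i\varpi}$. Here $I=\Lambda-G$, and $\varpi$ is the longitude of the pericentre.

Since $\varepsilon a=O(\kappa^{8/3})$, the scaled Hamiltonian is
$$-\frac{\omega^4}{2\Lambda^2}+\kappa(\Lambda-I-J)-\varepsilon r^2P_2(q_1/r)+O(\kappa^{8/3}).$$
Solving the energy equation for $\Lambda$ gives the Hamiltonian with time $\ell$:
$$\text{const}+\kappa(I+J)+\tfrac32\kappa^2(I+J)^2+\varepsilon R(u,w,\ell)+O(\kappa^{8/3}).$$
Here $R=r^2P_2(q_1/r)$ is evaluated at $\Lambda=\omega=1$. The error is uniform, with derivatives, on a fixed neighbourhood of $0$.

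One averaging step, $O(\kappa^2)$-close to the identity, replaces $R$ by its $\ell$-average $\bar R$ with an error $O(\kappa^3)$. The function $\bar R$ is even in $u$ and in $w$.

The inverse of $\partial_\ell-i\kappa$ on periodic functions has norm $O(1/\kappa)$. By contraction there is a unique small planar $2\pi$-periodic solution, and it has size $O(\kappa^{5/3})$. By uniqueness it is symmetric. It lies in $\mathcal X$ because $t\ge12.5\sqrt\mu\,\kappa$. So it is $\gamma_E$.

After translation to this solution, the Floquet transformation is $O(\kappa)$-close to the identity. The cubic terms are $O(\kappa^{8/3})$ and their divisors are at least $\kappa/2$, so they contribute $O(\kappa^{13/3})$ to the quartic terms.

To the stated accuracy it thus remains to average $\bar R$ over $\varpi$ and $\Omega$. In terms of the eccentricity $e$ and the inclination $\iota$, this is the standard quadrupole average
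$$\tfrac1{16}(2+3e^2)(3\cos^2\iota-1).$$
With $e^2=2I-I^2$ and $\cos\iota=1-J/(1-I)$, it equals
$$\tfrac14+\tfrac34(I-J)-\tfrac38I^2-3IJ+\tfrac38J^2+O\big((I+J)^3\big).\qquad∎$$

In particular,
$$(AC-B^2)/\kappa^4\longrightarrow9\mu\big(2-\tfrac{17}{16}\mu\big)>0 .$$
Consider the functions $A$, $AC-B^2$, and $k_1\alpha+k_2\beta$ for integers with $0<|k_1|+|k_2|\le4$. By Lemma 7, none of them vanishes when $E$ is sufficiently negative. By Section 5, they are analytic on $(-\infty,E_*]$, including at the endpoint. So the set $\mathcal F_\mu$ of their zeros is finite.

Let $E\notin\mathcal F_\mu$. Then $\alpha\ne\beta$, so $D=0$.

For part 1, apply Proposition 1(b) with $iw$ in place of $w$. Real initial values are then fixed by the time-reversing reflection in the $q_1q_3$-plane. Part 2 follows from Proposition 1(a).

For part 3 we use the KAM theorem in the following form [A, Appendix 8]. Suppose an elliptic fixed point of an analytic symplectic map has no resonance of order at most four and has a nonsingular Birkhoff matrix. Then every neighbourhood of it contains a set of invariant Lagrangian tori of positive measure. In dimension two the tori are curves surrounding the point, which is therefore stable.

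The hypotheses hold for the spatial and the planar return maps of $\gamma_E$, by (14) and the definition of $\mathcal F_\mu$. This gives part 3 and planar stability. The spatial flow has invariant sets of arbitrarily small positive measure, so it is not ergodic. ∎

**Remark.** Both theorems also hold for the spatial Hill lunar problem. In the scaled equations take $\mu=1$, $\varepsilon_l=0$ for $l\ge3$, and $-2E=\mathcal E(n)$. The critical value satisfies $-2E_1=3^{4/3}>\mathcal E(11.5)$, and the proofs are unchanged.
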